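\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{propose}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\ess}{\sigma_{ess}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}

\title{Zero Energy Bound States in Many--Particle Systems\\ with Critical Subsystems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when a virtual level of $N\geq3$ particles in $\R^3$ is a square integrable
state, allowing the subsystems to have virtual levels of their own. For $N=4$ this is the
case if and only if no triple has a virtual level. For $N\neq4$ it is the case if and only if
the system cannot be split into two clusters, each of which is a single particle or has a
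virtual level, provided that no proper subsystem of four or more particles has a zero energy
resonance. We also prove the absorption of eigenvalues, find the optimal power of decay, and
show that four particles with essential spectrum $[0,\infty)$ always have finitely many
negative eigenvalues.
\end{abstract}

\section{Introduction}\label{sec:1}

Gridnev \cite{g1} showed that an eigenvalue of $N\geq3$ particles which reaches the zero
energy threshold remains an eigenvalue there. He assumed that the pair potentials lie in
$L^1\cap L^2$, that no pair has a zero energy resonance, and that no subsystem has an
eigenvalue $E\leq0$. These conditions exclude virtual levels in all proper subsystems.
Barth, Bitter and Vugalter \cite{bbv} found a variational approach, which also covers higher
dimensions and gives decay estimates, and Barth and Bitter \cite{bb} obtained the asymptotics
of the zero energy ground state. Their results on the threshold eigenvalue likewise exclude
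virtual levels in subsystems. Without that restriction the only answer known to us is a
negative one: three particles with non--positive potentials of suitable decay have no
$L^2$ ground state at zero energy if a pair is resonant \cite{g2}. The theory of two--cluster
thresholds \cite{ks,sw} does not apply here, because zero is a threshold for all
decompositions of the system at once.

In this paper the subsystems may have virtual levels. The outcome is then governed by an
integer $\nu$, which is read off from the list of such subsystems. Theorem~\ref{th:1} extends
the absorption theorem of \cite{g1} to systems with $\nu\geq5$, and Theorem~\ref{th:2} shows
that for the ground state this condition is necessary as well as sufficient. The borderline
is the same as for one particle in $\R^\nu$, see \cite{hjl}. For $N=3,4$ the criterion needs
no assumption on the subsystems. For $N\geq5$ it admits zero energy bound states in all
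subsystems and resonances in pairs and triples; we do not obtain a full criterion when larger
subsystems are resonant. Finally, Theorem~\ref{th:3} shows that the four--body Efimov effect
conjectured in \cite[Conjecture~1]{g3} does not occur. Earlier finiteness theorems for four
particles, namely those of Vugal'ter and Zhislin (see \cite[Theorem~2]{g3}), of Gridnev
\cite{g3} and of \cite{bbv}, restrict the subsystems that may have virtual levels.

The passage from a Hardy inequality at infinity to a threshold eigenfunction by Agmon's
method \cite{agmon} is taken from \cite{bbv}. Cutoffs with a small localization error go back
to Vugal'ter and Zhislin \cite{vz}. The new ingredients are the Hardy inequality in the
presence of critical subsystems (Theorem~\ref{th:4}) and the matching obstruction to square
integrability (Lemmas~\ref{lem:moment}--\ref{lem:log}).

Let the particles have masses $m_i>0$ and positions $r_i\in\R^3$; no statistics is imposed.
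We give $X=\{\xi=(r_1,\dots,r_N):\sum m_ir_i=0\}$ the norm $|\xi|^2=2\sum m_i|r_i|^2$ and
study in $L^2(X)$ the operator
\begin{equation}\label{hami}
H=-\Delta+\sum_{i<j}V_{ij}(r_i-r_j),\qquad
V_{ij}\in L^2(\R^3)\cap L^p(\R^3)\ \text{ real},\quad 1<p<3/2 .
\end{equation}
This class contains $L^1\cap L^2$, as well as all $L^2_{loc}$ potentials that are
$O(|r|^{-2-\epsilon})$ at infinity. The domain of $H$ is $H^2(X)$, and $q$ denotes its
quadratic form on $H^1(X)$. Operator inequalities are meant in the sense of forms. We write
$\jp{\xi}=(1+|\xi|^2)^{1/2}$, and $\chi_R$ is the characteristic function of the ball
$|\xi|\leq R$. The positive constants $c,K$ may change from line to line.

A \emph{cluster} is a nonempty set $C\subseteq\{1,\dots,N\}$; it is \emph{proper} if $|C|<N$.
Let $X^C=\{\xi\in X:r_i=0\text{ for }i\notin C\}$, and let $\xi^C$ be the orthogonal
projection of $\xi$ onto $X^C$. By $H_C$ and $q_C$ we denote the operator (\ref{hami}) for
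the particles of $C$ and its form, with $H_C=0$ if $|C|=1$. A \emph{partition} $a$ always
consists of $|a|\geq2$ clusters. It gives the decompositions
\[
X=\Bigl(\bigoplus_{C\in a}X^C\Bigr)\oplus X_a,\qquad
H=H_a+I_a,\qquad H_a=\sum_{C\in a}H_C-\Delta_y ,
\]
where $y\in X_a$, $n_a:=\dim X_a=3(|a|-1)$, and $I_a$ is the sum of $V_{ij}$ over the pairs
separated by $a$.

We use the following standard facts. By the HVZ theorem \cite{cfks}, $\ess(H)=[0,\infty)$ if
and only if $H_C\geq0$ for all proper $C$; this is so, in particular, when $H\geq0$. The IMS
formula \cite{cfks} says that $q[f]=\sum q[J_if]-\sum\|f\nabla J_i\|^2$ for real Lipschitz
functions with $\sum J_i^2=1$. The potentials belong to the Kato class. Therefore the
Feynman--Kac formula holds, a ground state is unique and can be chosen nonnegative, and a
nonzero solution $0\leq u\in H^1_{loc}$ of $Hu=0$ is continuous and strictly positive
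\cite{as,simon}.

\begin{definition}\label{def1}
A cluster $C$ with $|C|\geq2$ has a \emph{virtual level} if $H_C\geq0$ and there is no
$\epsilon>0$ with $H_C\geq\epsilon\jp{\xi^C}^{-2}$. The virtual level is a \emph{bound state}
if zero is an eigenvalue of $H_C$, and a \emph{resonance} otherwise. A cluster is
\emph{critical} if it has a virtual level or consists of one particle.
\end{definition}

This is the notion of virtual level used in \cite[Definition~3]{g1}.

\begin{definition}\label{def2}
A \emph{channel} of a cluster $S$ with $|S|\geq3$ is a partition $a$ of $S$ into critical
clusters. Its \emph{dimension} is
\[
\nu(a)=3(|a|-1)+\#\{C\in a:|C|=2\}.
\]
We let $\nu(S)$ be the least dimension of a channel of $S$, and put $\nu=\nu(\{1,\dots,N\})$.
\end{definition}

Thus $3\leq\nu\leq3N-3$, and $\nu(S)\geq4$ for every triple $S$. A critical pair counts as
one dimension because its zero energy solution behaves like $1/|x|$, so that the integral of
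its square over a ball grows linearly with the radius.

\begin{propose}\label{prop:1}
If $|S|=3$ and $H_S\geq0$, then $S$ contains at most one critical pair.
\end{propose}

This is a weak form of the Efimov effect \cite{yafaev,tamura}. A short proof for the
potentials in (\ref{hami}) is given in Appendix~\ref{app:B}.

\section{Main Result}\label{sec:2}

From now on $N\geq3$. Two requirements enter the statements.
\begin{itemize}
\item[R1] $\ess(H)=[0,\infty)$, and the critical pairs are mutually disjoint.
\item[R2] $\nu(C)\geq4$ for every critical proper cluster $C$ with $|C|\geq4$.
\end{itemize}
By Proposition~\ref{prop:1}, R1 holds if $H\geq0$, and for $N\geq4$ its second half follows
from the first. R2 is void for $N\leq4$. By Theorem~\ref{th:2} below, applied to $C$, it also
holds whenever no proper cluster of four or more particles has a resonance. Both requirements
pass from $H$ to every $H_C$ with $|C|\geq3$.

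\begin{theorem}\label{th:1}
Let $H$ satisfy R1 and R2, and let $\nu\geq5$.
\begin{itemize}
\item[(a)] Let $U$ be a sum of pair potentials of the class (\ref{hami}) such that
$\ess(H+U)=[0,\infty)$. Assume that $(H+\epsilon_nU)\psi_n=E_n\psi_n$, where $\|\psi_n\|=1$,
$0\leq\epsilon_n\to0$ and $0\geq E_n\to0$. Then a subsequence of $\psi_n$ converges in norm
to some $\psi_0\in H^2(X)$ with $H\psi_0=0$.
\item[(b)] Every eigenfunction $\psi$ of $H$ with eigenvalue zero satisfies
$\jp{\xi}^\beta\psi\in L^2$ for $\beta<(\nu-4)/2$. If $H\geq0$, then
$\jp{\xi}^\beta\psi\notin L^2$ for $\beta>(\nu-4)/2$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{th:2}
Let $H$ have a virtual level, and assume that no proper cluster of four or more particles has
a resonance. Then zero is an eigenvalue of $H$ if and only if $\nu\geq5$. For $N=4$ this
means that no triple is critical. For $N\neq4$ it means that the system has no partition into
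two critical clusters.
\end{theorem}

\begin{theorem}\label{th:3}
If $H$ satisfies R1 and R2, it has finitely many negative eigenvalues. In particular, this is
true for every system of four particles with $\ess(H)=[0,\infty)$.
\end{theorem}

Theorem~1 of \cite{g1} concerns $H(\lambda)=-\Delta+\lambda\sum V_{ij}$ with
$\lambda_n\to\lambda_{cr}$, and it is contained in the case $\nu=3N-3$ of
Theorem~\ref{th:1}(a). Indeed, under its hypotheses no proper cluster of $H(\lambda_{cr})$
with $|C|\geq2$ is critical: a smallest one would have $|C|\geq3$ and $\nu(C)=3|C|-3\geq6$,
hence a bound state by Theorem~\ref{th:2}. It remains to pass to a subsequence on which
$\lambda_n-\lambda_{cr}$ has a fixed sign or vanishes, and to take
$U=(\lambda_1-\lambda_{cr})\sum V_{ij}$.

The following example shows that, in contrast to the three--body case, a resonant pair is
compatible with an $L^2$ ground state at zero energy. Take equal masses and an even
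$v\in C_0^\infty$, $v\leq0$, which makes a pair critical. Let $H^{(N)}(\lambda)$ have
$V_{12}=v$ and $V_{ij}=\lambda v$ for all other pairs, and put
$\lambda_N=\max\{\lambda\in[0,1]:H^{(N)}(\lambda)\geq0\}$. A product trial state has energy
at most $KN-c\lambda N^2$, so $\lambda_N\to0$. On the other hand, $\lambda_N>0$ by
(\ref{sob}) below. Hence $\lambda_N<\lambda_{N-1}$ for infinitely many $N\geq4$. For such $N$
all proper clusters have $H_C(\lambda_{N-1})\geq0$, because $v\leq\lambda v$. If $|C|\geq2$
and $C\neq\{1,2\}$, then $H_C(0)\geq c\jp{\xi^C}^{-2}$ by Hardy's inequality in $\R^3$, so by
convexity $C$ is not critical at $\lambda_N$. Thus $H=H^{(N)}(\lambda_N)\geq0$ has
$\nu=3N-5$. Theorem~\ref{th:1}(a), applied to the ground states as
$\lambda\downarrow\lambda_N$, gives the bound state.

The proofs rest on Theorem~\ref{th:4} in Appendix~\ref{app:A}. It states that under R1 and
R2, for every $\kappa<(\nu-2)^2/4$ there are $K$ and $R$ such that
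\begin{equation}\label{hardy}
H\geq\kappa\jp{\xi}^{-2}-K\chi_R .
\end{equation}
We first derive the theorems and then prove the lemmas they use. The appendices use nothing
from this section except Lemma~\ref{lem:kernel}, whose proof is independent of the rest.

\begin{proof}[Proof of Theorem~\ref{th:1}]
(a) Put $H'=H+U/2$. For proper $C$ we have $H'_C=\frac12H_C+\frac12(H+U)_C\geq\frac12H_C$.
So a proper cluster that is critical for $H'$ is critical for $H$. Consequently $H'$ also
satisfies R1, R2 and $\nu\geq5$. Both $H$ and $H'$ obey (\ref{hardy}) with $\kappa=2$ and
common $K,R$, and by convexity so does $H+\epsilon U$ for $0\leq\epsilon\leq1/2$.
Lemma~\ref{lem:agmon} with $\alpha=4/3$ shows that $\|\jp{\xi}^{1/3}\psi_n\|$ is bounded for
large $n$. By the eigenvalue equation $\psi_n$ is bounded in $H^2$. Rellich's theorem gives a
subsequence converging in norm. Since $H\psi_n=E_n\psi_n-\epsilon_nU\psi_n\to0$ and $H$ is
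closed, the limit lies in the kernel of $H$.

(b) The first assertion follows from (\ref{hardy}) and Lemma~\ref{lem:agmon}. For the second,
take a channel $a$ with $\nu(a)=\nu$. By R2 and Lemma~\ref{lem:Z}(i)--(iii), the integrand in
(\ref{moment}) is at least $c_\epsilon t^{1+\beta-\nu/2-\epsilon}$ for every $\epsilon>0$.
The integral diverges when $\beta>(\nu-4)/2$, so $\jp{\xi}^\beta\psi\notin L^2$ by
Lemma~\ref{lem:moment}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}]
We use induction on $N$. Since $H\geq0$, R1 holds. A critical proper cluster $C$ with
$|C|\geq4$ has a bound state and satisfies the hypotheses of the theorem, so $\nu(C)\geq5$ by
induction. (For $N\leq4$ there is no such cluster.) Hence R2 holds. If $\nu\geq5$,
Lemma~\ref{lem:sol} provides the eigenfunction.

The inequality $\nu\leq4$ means that there is a channel $\{C,C'\}$ in which at most one
cluster is a pair. This gives the two reformulations in the theorem. In such a channel, a
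cluster other than a pair is a single particle, is a triple, or has a bound state. By
Lemma~\ref{lem:Z}, in all cases
\[
t^{-1/2}Z_C(t)Z_{C'}(t)\geq\frac{c}{t\log t}\qquad(t\geq2).
\]
So the integral (\ref{moment}) diverges for $\beta=0$, and by Lemma~\ref{lem:moment} zero is
not an eigenvalue.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:3}]
Since $\nu\geq3$, (\ref{hardy}) holds with some $\kappa>0$. Because
$\int^\infty dr/\jp{r}=\infty$, there is a radial function $\theta$ with
$|\nabla\theta|^2\leq\kappa\jp{\xi}^{-2}$ which vanishes for $|\xi|\leq R$ and equals $\pi/2$
outside a larger ball $B$. The IMS formula and (\ref{hardy}) for $f\sin\theta$ give
\[
q[f]\geq q[f\cos\theta]-\kappa\|f\cos\theta\|^2 .
\]
The Dirichlet realization of $H$ in $B$ has finitely many eigenvalues below $\kappa$. Hence
$q\geq0$ on a subspace of finite codimension.
\end{proof}

\begin{lemma}\label{lem:agmon}
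Let $A$ be an operator of the form (\ref{hami}) plus a bounded real potential. Assume that
$A\geq\kappa\jp{\xi}^{-2}+P-K\chi_R$ with a function $P\geq0$. If $\psi$ is an eigenfunction
of $A$ with eigenvalue $E\leq0$ and $0\leq\alpha<\sqrt\kappa$, then
\[
(\kappa-\alpha^2)\|\jp{\xi}^{\alpha-1}\psi\|^2+\|P^{1/2}\jp{\xi}^\alpha\psi\|^2
\leq K\jp{R}^{2\alpha}\|\chi_R\psi\|^2 .
\]
\end{lemma}
\begin{proof}
For $\omega=\min(\jp{\xi},T)^\alpha$ the eigenvalue equation gives
\[
(\omega\psi,A\omega\psi)=E\|\omega\psi\|^2+\|\psi\nabla\omega\|^2
\leq\alpha^2\|\jp{\xi}^{-1}\omega\psi\|^2 .
\]
Insert the lower bound on $A$ and let $T\to\infty$.
\end{proof}

\begin{lemma}\label{lem:sol}
Let $H$ satisfy R1 and R2 and have a virtual level. Then there are $R_0$ and
$0\leq u_n\in H^2(X)$ with
\begin{equation}\label{un}
(H-n^{-1}\chi_{R_0})u_n=E_nu_n,\qquad -n^{-1}\leq E_n<0,\qquad\|\chi_{R_0}u_n\|=1,
\end{equation}
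and $\sup_n\|\jp{\xi}^{\alpha-1}u_n\|<\infty$ for all $\alpha<(\nu-2)/2$. A subsequence
converges in $L^2_{loc}$ to a strictly positive solution $u\in H^1_{loc}$ of $Hu=0$. If
$\nu\geq5$, then $u$ is an eigenfunction.
\end{lemma}
\begin{proof}
Fix one inequality (\ref{hardy}) with $\kappa>0$ and call its radius $R_0$. If
$H\geq\epsilon\chi_{R_0}$ with $\epsilon>0$, then
$(K+\epsilon)H\geq\epsilon\kappa\jp{\xi}^{-2}$, which contradicts the virtual level. So
$H-n^{-1}\chi_{R_0}$ has negative spectrum. This spectrum is discrete, since $\chi_{R_0}$ is
relatively compact, and the ground state gives (\ref{un}).

Lemma~\ref{lem:agmon} with $\alpha=0$ bounds $\|\jp{\xi}^{-1}u_n\|$, and hence
$\|\chi_Ru_n\|$ for each $R$. A second application, with $\alpha^2<\kappa<(\nu-2)^2/4$, gives
the weighted bound. For real $\zeta\in C_0^\infty$ we have
$q[\zeta u_n]\leq\|\zeta u_n\|^2+\|u_n\nabla\zeta\|^2$, so $u_n$ is bounded in $H^1_{loc}$.
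A subsequence therefore converges, weakly in $H^1_{loc}$ and strongly in $L^2_{loc}$, to a
solution $u\geq0$ with $\|\chi_{R_0}u\|=1$. If $\nu\geq5$, we may take $\alpha=1$. Then $u_n$
is bounded in $L^2$ and $Hu_n\to0$ in $L^2$, so the weak limit $u$ is in the kernel of $H$.
\end{proof}

The next lemma is the usual Jensen bound for the Feynman--Kac formula, applied only to the
motion between the clusters.

\begin{lemma}\label{lem:kernel}
Let $H$ be any operator (\ref{hami}) with $N\geq2$, let $a$ be a partition and let $R>0$.
There is $c>0$ such that the integral kernels satisfy $e^{-t(H+\chi_R)}\geq c\,e^{-tH_a}$ for
all $t>0$.
\end{lemma}
\begin{proof}
The function $I_a+\chi_R$ is bounded above by a finite sum of terms $W(r_i-r_j)$, where
$0\leq W\in L^2\cap L^p$ and $i,j$ are separated by $a$. Represent the kernels by a Brownian
bridge in $X$ of duration $t$. Its components in $X_a$ and $X_a^\perp$ are independent, and
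we condition on the latter. At time $s$ the vector $r_i-r_j$ is then an isotropic Gaussian in
$\R^3$ with variance proportional to $\sigma=s(t-s)/t\geq\frac12\min(s,t-s)$. By H\"older's
inequality the conditional expectation of $W(r_i-r_j)$ is at most
$K\min(\sigma^{-3/4},\sigma^{-3/(2p)})$, whatever the mean of the Gaussian. Since
$3/4<1<3/(2p)$, the conditional expectation of $\int_0^t(I_a+\chi_R)\,ds$ is bounded above by
a constant $K'$. This constant is independent of $t$, of the endpoints and of the
conditioning. Jensen's inequality gives the claim with $c=e^{-K'}$.
\end{proof}

For a cluster with $H_C\geq0$ we define the positive non--increasing function
\[
Z_C(t)=(\chi_1,e^{-tH_C}\chi_1)_{L^2(X^C)},
\]
with $Z_C=1$ if $|C|=1$.

\begin{lemma}\label{lem:moment}
Let $H\geq0$ have an eigenfunction $\psi$ with eigenvalue zero, and let
$\jp{\xi}^\beta\psi\in L^2$ for some $\beta\geq0$. Then for every partition $a$
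\begin{equation}\label{moment}
\int_2^\infty t^{\,1+\beta-n_a/2}\prod_{C\in a}Z_C(t)\,dt<\infty .
\end{equation}
\end{lemma}
\begin{proof}
We may take $\psi$ continuous and strictly positive. Let $f=g(y)\prod_{C\in a}\chi_1(\xi^C)$,
where $g$ is the characteristic function of the unit ball of $X_a$. Then $\chi_R\psi\geq cf$
for large $R$. From $(H+\chi_R)\psi=\chi_R\psi$ we get
\[
\psi=e^{-T(H+\chi_R)}\psi+\int_0^Te^{-t(H+\chi_R)}\chi_R\psi\,dt .
\]
The first term is nonnegative, so Lemma~\ref{lem:kernel} yields
$\psi\geq c\int_0^\infty e^{-tH_a}f\,dt$. With $g_t=e^{t\Delta_y}g$ it follows that
\[
\||y|^\beta\psi\|^2\geq c\int_0^\infty\!\!\int_0^\infty\prod_{C\in a}Z_C(s+t)
\Bigl(\int_{X_a}|y|^{2\beta}g_sg_t\,dy\Bigr)ds\,dt .
\]
Keep only the region where $T=s+t\geq2$ and $T/3\leq s\leq2T/3$. There
$g_s,g_t\geq cT^{-n_a/2}$ for $|y|\leq\sqrt T$, so the inner integral is at least
$cT^{\beta-n_a/2}$. Integration over $s$ at fixed $T$ gives (\ref{moment}).
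\end{proof}

\begin{lemma}\label{lem:Z}
Let $C$ be critical. For $t\geq2$ we have
\begin{itemize}
\item[(i)] $Z_C(t)\geq c$, if $|C|=1$ or $C$ has a bound state;
\item[(ii)] $Z_C(t)\geq ct^{-1/2}$, if $|C|=2$;
\item[(iii)] $Z_C(t)\geq c_\epsilon t^{-\epsilon}$ for every $\epsilon>0$, if $|C|\geq3$,
$H_C$ satisfies R2 and $\nu(C)\geq4$;
\item[(iv)] $Z_C(t)\geq c/\log t$, if $|C|=3$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) follows from the spectral theorem and the positivity of the ground state. In the
other cases it suffices to consider large $t$. Let $u>0$ be the solution of $H_Cu=0$ given by
Lemma~\ref{lem:sol}, or by Lemma~\ref{lem:phi} for a pair, and put $M(R)=\|\chi_Ru\|^2$. For
$R\geq2$ take $0\leq\zeta\leq1$ with $\zeta=1$ for $|\xi|\leq R/2$, $\zeta=0$ for
$|\xi|\geq R$, and $|\nabla\zeta|\leq2/R$. Since $q_C[\zeta u]=\|u\nabla\zeta\|^2$, the
Cauchy--Schwarz inequality gives
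\[
(\chi_1,u)^2=(\chi_1,\zeta u)^2\leq5R^{-2}M(R)\,\bigl(\chi_1,(H_C+R^{-2})^{-1}\chi_1\bigr).
\]
The last factor equals $\int_0^\infty e^{-s/R^2}Z_C(s)\,ds$, which is at most
$\int_0^tZ_C(s)\,ds+R^2Z_C(t)$. Therefore
\begin{equation}\label{taub}
Z_C(t)\geq\frac{c}{M(R)}-\frac1{R^2}\int_0^tZ_C(s)\,ds .
\end{equation}
The choice $R=t$ gives $Z_C(t)\geq c/M(t)-K/t$. In case (iii) we have
$M(t)\leq K_\epsilon t^\epsilon$ by Lemma~\ref{lem:sol}, and in case (iv) we have
$M(t)\leq K\log t$ by Lemma~\ref{lem:log}.

In case (ii), $M(R)\leq KR$ by Lemma~\ref{lem:phi}, while (\ref{pairres}) gives
\[
\int_0^tZ_C(s)\,ds\leq e\,\bigl(\chi_1,(H_C+t^{-1})^{-1}\chi_1\bigr)\leq K\sqrt t .
\]
With $R=A\sqrt t$, (\ref{taub}) becomes $Z_C(t)\geq(cA^{-1}-KA^{-2})t^{-1/2}$. Now fix $A$
large.
\end{proof}

A logarithm of the following kind was found in \cite{g4}, for non--positive potentials, in
the dependence of the three--body energy on the coupling constant.

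\begin{lemma}\label{lem:log}
Let $N=3$ and let $H$ have a virtual level. Then the solution in Lemma~\ref{lem:sol}
satisfies $\|\chi_Ru\|^2\leq K\log R$ for $R\geq2$.
\end{lemma}
\begin{proof}
If no pair is critical, then $\nu=6$ and $u\in L^2$. Otherwise, by Proposition~\ref{prop:1},
exactly one pair is critical, say $\{1,2\}$. Write $\xi=(x,y)$ with $x=\xi^{\{1,2\}}$, and
put $h=H_{\{1,2\}}$ and $P=|V_{13}|+|V_{23}|+\chi_{R_0}$.

By Lemma~\ref{lem:phi} and Sobolev's inequality, the other two pairs remain nonnegative and
non--critical when $V_{i3}$ is replaced by $V_{i3}-\epsilon|V_{i3}|$ with small $\epsilon>0$.
The modified system has $\nu=4$. So for every $\kappa<1$ Theorem~\ref{th:4} gives
$H\geq\kappa\jp{\xi}^{-2}+\epsilon P-K\chi_{R'}$ with some $K,R'$. By Lemma~\ref{lem:agmon},
\[
\sup_n\|P^{1/2}\jp{\xi}^\alpha u_n\|<\infty\qquad(\alpha<1).
\]
The exponent $p'$ dual to $p$ exceeds $3$, so we can fix $\alpha<1$ with
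$\gamma:=\alpha-3/(2p')>1/2$. H\"older's inequality gives
$\int P\jp{\xi}^{-2\alpha}dy\leq K\jp{x}^{-2\gamma}$.

Equation (\ref{un}) has the form $(h-\Delta_y+|E_n|)u_n=s_n$ with $|s_n|\leq Pu_n$. Let a hat
denote the Fourier transform in $y$, with dual variable $k\in\R^3$. By the Cauchy--Schwarz
inequality,
\[
|\hat s_n(x,k)|^2\leq K\jp{x}^{-2\gamma}\int P\jp{\xi}^{2\alpha}u_n^2\,dy .
\]
Hence $\|\jp{x}^\gamma\hat s_n(\cdot,k)\|\leq K$ uniformly in $n$ and $k$. Since
$\hat u_n=(h+|k|^2+|E_n|)^{-1}\hat s_n$, the bounds $h\geq0$ and (\ref{pairres}) imply
\[
\|\hat u_n(\cdot,k)\|^2\leq K\min(|k|^{-3},|k|^{-4}).
\]
Split $u_n=u_n'+u_n''$ according to $|k|\geq1/R$ and $|k|<1/R$. Then $\|u_n'\|^2\leq K\log R$
by Plancherel's theorem. Moreover,
\[
\sup_y\|u_n''(\cdot,y)\|\leq K\int_{|k|<1/R}|k|^{-3/2}dk\leq KR^{-3/2},
\]
so $\|\chi_Ru_n''\|^2\leq K$. It remains to let $n\to\infty$.
\end{proof}

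\appendix
\section{The Hardy Inequality at Infinity}\label{app:A}

All $o(\cdot)$ terms in the appendices are uniform in the test function $f$. We begin by
removing the interaction between distant clusters.

\begin{lemma}\label{lem:tail}
Let $a$ be a partition. If $f\in H^1(X)$ is supported where $|\xi^{\{i,j\}}|\geq\ell$ for all
pairs separated by $a$, then
\[
q[f]\geq\sum_{C\in a}q_C[f]+(1-o(1))\|\nabla_yf\|^2\qquad(\ell\to\infty).
\]
\end{lemma}
\begin{proof}
Let $i,j$ be separated by $a$. When all $\xi^C$, $C\in a$, are fixed, $r_i-r_j$ is an affine
function of $y$ with a fixed surjective linear part. H\"older's and Sobolev's inequalities in
the three corresponding directions of $X_a$ give
\begin{equation}\label{sob}
(f,|W(r_i-r_j)|f)\leq K\|W\|_{3/2}\|\nabla_yf\|^2
\end{equation}
for all $f\in H^1(X)$ and $W\in L^{3/2}(\R^3)$. Apply this to the part of $V_{ij}$ in
$|\xi^{\{i,j\}}|\geq\ell$, whose $L^{3/2}$ norm tends to zero.
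\end{proof}

\begin{theorem}\label{th:4}
Let $H$ satisfy R1 and R2. Then for every $\kappa<(\nu-2)^2/4$ there are $K$ and $R$ such
that (\ref{hardy}) holds.
\end{theorem}

We shall localize in the size of every cluster except the critical pairs. When subsystems are
critical, no fraction of the full kinetic energy is available to pay for the localization
error. The error is controlled by $H$ itself, through the estimate (\ref{tame}), which is
carried along in the induction.

\begin{proof}
Let $\mathcal G$ be the family of clusters that have at least two particles and are not
critical pairs. For a cluster $S$ put
\[
W_S^\rho=\sum_{C\in\mathcal G,\ C\subseteq S}\one_{\{|\xi^C|\geq\rho\}}\,|\xi^C|^{-2}.
\]
Call a proper cluster $S$ \emph{tame} if there is $K$, independent of $\rho$, such that
\begin{equation}\label{tame}
W_S^\rho\leq KH_S+o(\rho^{-2})\qquad(\rho\to\infty).
\end{equation}
Single particles and critical pairs are tame, since $W_S^\rho=0$ for them. The other pairs
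are tame by Definition~\ref{def1}.

Now let $s=|S|\geq3$ and assume that all $C\subsetneq S$ are tame. We show that $H_S$
satisfies (\ref{hardy}) for all $\kappa<\kappa_0:=(\nu(S)-2)^2/4$, and that $S$ is tame if it
is proper. The theorem then follows by induction. Below $\xi=\xi^S$ and $q=q_S$, and
partitions are partitions of $S$.

\medskip
\emph{Step 1. An a priori bound.}
There are $K_1,K_2>0$ such that, as $\rho\to\infty$, all $f$ supported in $|\xi|\geq\rho/2$
satisfy
\begin{equation}\label{apriori}
(f,W_S^\rho f)\leq K_1q[f]+K_2\|f/|\xi|\|^2+o(\rho^{-2})\|f\|^2 .
\end{equation}
To see this, take the Ruelle--Simon partition of unity \cite[Sec.~3.3]{cfks}. Its functions
$J_a$ are indexed by the partitions into two clusters, and $\sum J_a^2=1$. For $|\xi|\geq1$
one has $|\nabla J_a|\leq K/|\xi|$, and $|\xi^{\{i,j\}}|\geq c|\xi|$ on the support of $J_a$
whenever $a$ separates $i$ and $j$. On this support a cluster $C$ that meets both parts of
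$a$ has $|\xi^C|\geq c|\xi|$. Hence
$W_S^\rho\leq\sum_{C\in a}W_C^\rho+K|\xi|^{-2}$ there. Tameness and Lemma~\ref{lem:tail} give
(\ref{apriori}) for each $J_af$. Summing over $a$ with the IMS formula proves
(\ref{apriori}).

\medskip
\emph{Step 2. Localization in an annulus.}
Fix $\Lambda>1$ and let $f$ be supported in $R\leq|\xi|\leq\Lambda R$. There is $K_0\geq1$
such that
\begin{equation}\label{union}
|\xi^{C\cup C'}|\leq K_0\max(|\xi^C|,|\xi^{C'}|)\qquad\text{if }C\cap C'\neq\emptyset,
\end{equation}
because in this case $\xi^C=\xi^{C'}=0$ implies $\xi^{C\cup C'}=0$. Let $0<\delta<1/K_0$ and
introduce the scales
\[
\ell_k=\delta^{2(s-k)}R,\qquad k=2,\dots,s .
\]
Let $\mathcal G'=\{C\in\mathcal G:C\subsetneq S\}$. For $C\in\mathcal G'$ with $|C|=k$, let
$\theta_C=0$ for $|\xi^C|\leq\ell_k$, let $\theta_C=\pi/2$ for
$|\xi^C|\geq\ell_k/\delta=\delta\ell_{k+1}$, and let $\theta_C$ be linear in $\log|\xi^C|$ in
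between. For $F\subseteq\mathcal G'$ set
\[
f_F=f\prod_{C\in F}\cos\theta_C\prod_{C\in\mathcal G'\setminus F}\sin\theta_C .
\]
Then $\sum_F|f_F|^2=|f|^2$, and the IMS error is $\sum_C|\nabla\theta_C|^2$. Thus
\begin{equation}\label{ims}
q[f]\geq\sum_Fq[f_F]-\eta\,(f,W_S^{\ell_2}f),\qquad
\eta=\Bigl(\frac{\pi}{2\log\delta}\Bigr)^2 .
\end{equation}

Fix $F$ with $f_F\neq0$. On the support of $f_F$ we have
\begin{equation}\label{supp}
|\xi^C|\leq\delta\ell_{|C|+1}\quad(C\in F),\qquad
|\xi^C|\geq\ell_{|C|}\quad(C\in\mathcal G\setminus F,\ C\subseteq S).
\end{equation}
The second inequality includes $C=S$, since $\ell_s=R$.

The maximal elements of $F$ with respect to inclusion are disjoint. Indeed, if two of them
intersected, their union would be an element of $\mathcal G\setminus F$, with a size $k$
larger than either of theirs. Then (\ref{union}) and (\ref{supp}) would give
$\ell_k\leq K_0\delta\ell_k$, which is false. Let $a$ consist of the maximal elements of $F$,
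the critical pairs in $S$ that meet none of them, and the remaining single particles. By R1
this is a partition of $S$.

We claim that $|\xi^{\{i,j\}}|\geq\ell_2$ on the support of $f_F$ whenever $a$ separates $i$
and $j$. If $\{i,j\}$ is not critical, it belongs to $\mathcal G\setminus F$ and
(\ref{supp}) applies. If it is critical, it meets a maximal element $C$ of $F$, say $i\in C$
and $j\notin C$. Then $C\cup\{j\}\in\mathcal G\setminus F$ has size $k=|C|+1\geq3$, and
\[
\ell_k\leq K_0\max\bigl(\delta\ell_k,|\xi^{\{i,j\}}|\bigr).
\]
Hence $|\xi^{\{i,j\}}|\geq\ell_k/K_0\geq\ell_2$, as claimed. For fixed $\delta$ and
$R\to\infty$, Lemma~\ref{lem:tail} now gives
\begin{equation}\label{piece}
q[f_F]\geq\sum_{C\in a}q_C[f_F]+(1-o(1))\|\nabla_yf_F\|^2 .
\end{equation}
All terms on the right are nonnegative.

\medskip
\emph{Step 3. The localized pieces.}
For every sufficiently small $\delta$ we show that
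\begin{equation}\label{piece2}
q[f_F]\geq(\kappa_0-o(1))\|f_F/|\xi|\|^2\qquad(R\to\infty).
\end{equation}
Suppose first that some $C\in a$ is not critical. Then $C\in F$, so
$\jp{\xi^C}^2\leq1+\delta^2R^2\leq2\delta^2|\xi|^2$ on the support of $f_F$ for large $R$.
Since $H_C\geq c\jp{\xi^C}^{-2}$, (\ref{piece2}) follows as soon as
$c/(2\delta^2)\geq\kappa_0$.

Otherwise $a$ is a channel. Let $z$ consist of $y$ and the internal coordinates of the pairs
in $a$. The larger clusters of $a$ belong to $F$, so
$|\xi|^2-s\delta^2R^2\leq|z|^2\leq|\xi|^2$ on the support of $f_F$. In particular
$|z|\geq R/2$ for small $\delta$. Drop the terms with $|C|\geq3$ in (\ref{piece}), and apply
Lemma~\ref{lem:model}(a) in $z$ with the other variables fixed. Since $\nu(a)\geq\nu(S)$, we
obtain (\ref{piece2}).

\medskip
\emph{Step 4. Summation.}
Insert (\ref{piece2}) and (\ref{apriori}), with $\rho=\ell_2$, into (\ref{ims}). For fixed
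$\delta$ and $\Lambda$ we have $o(\ell_2^{-2})\|f\|^2=o(1)\|f/|\xi|\|^2$. Therefore
\[
(1+\eta K_1)\,q[f]\geq(\kappa_0-\eta K_2-o(1))\|f/|\xi|\|^2 .
\]
The constants $K_1,K_2$ do not depend on $\delta$, and $\eta\to0$ as $\delta\to0$. So for any
$\kappa'<\kappa_0$ and any $\Lambda$, the inequality $q[f]\geq\kappa'\|f/|\xi|\|^2$ holds in
all annuli $R\leq|\xi|\leq\Lambda R$ with $R$ large enough.

To combine the annuli, put $t=L^{-1}\log|\xi|$ and $\Lambda=e^{2L}$. Use the partition of
unity formed by the functions $\cos(\pi(t-j)/2)\one_{\{|t-j|\leq1\}}$ for integers
$j\geq j_0$, with $j_0$ large, and by one more function of compact support. Its IMS error
vanishes near the origin and is at most $(\pi/2L)^2|\xi|^{-2}$. On the compactly supported
piece we use only that $H_S$ is bounded below. This gives (\ref{hardy}) for $H_S$ with
$\kappa=\kappa'-(\pi/2L)^2$, which can be taken arbitrarily close to $\kappa_0$.

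\medskip
\emph{Step 5. Tameness.}
Let $S$ be proper, so that $H_S\geq0$. Then
\begin{equation}\label{cut}
\one_{\{|\xi|\geq\rho\}}|\xi|^{-2}\leq KH_S+o(\rho^{-2})\qquad(\rho\to\infty).
\end{equation}
If $S$ is not critical, this follows from Definition~\ref{def1}. If $S$ is critical, then
$\nu(S)\geq4$, by R2 or because $S$ is a triple. In that case $\kappa_0\geq1$, and
(\ref{cut}) follows from Step~4 and Lemma~\ref{lem:cut}.

Take $\theta$ with $\theta=0$ for $|\xi|\leq\rho/2$, $\theta=\pi/2$ for $|\xi|\geq\rho$, and
$|\nabla\theta|\leq\pi/\rho$. For any $f\in H^1$ put $f'=f\sin\theta$. Since $W_S^\rho$
vanishes for $|\xi|<\rho$, we have $(f,W_S^\rho f)=(f',W_S^\rho f')$. The IMS formula and
$H_S\geq0$ give
\[
q[f']\leq q[f]+\pi^2\|\one_{\{|\xi|\geq\rho/2\}}f/|\xi|\|^2 .
\]
Applying (\ref{apriori}) to $f'$, and then (\ref{cut}) with $\rho/2$ in place of $\rho$, we
get (\ref{tame}).
\end{proof}

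\begin{lemma}\label{lem:cut}
Let $H_S\geq0$ satisfy an inequality (\ref{hardy}) for every $\kappa<1$. Then (\ref{cut})
holds with $K=2$.
\end{lemma}
\begin{proof}
Fix $0<\epsilon\leq1/2$ and $L\geq1$, and put $t=\log(|\xi|/\rho)$. Let $v(t)=e^t(1+t/L)$ on
$[-L,0]$, with $v=0$ for $t<-L$ and $v=1$ for $t>0$. Set $\theta=2\arctan v$. The function
$f\sin\theta$ is supported in $|\xi|\geq\rho e^{-L}$, so for large $\rho$ its energy is at
least $(1-\epsilon)\|f\sin\theta/|\xi|\|^2$. The energy of $f\cos\theta$ is nonnegative. By
the IMS formula,
\[
H_S\geq\frac{(1-\epsilon)\sin^2\theta-\theta'^2}{|\xi|^2}
=\frac{4\bigl((1-\epsilon)v^2-v'^2\bigr)}{(1+v^2)^2|\xi|^2}.
\]
For $t>0$ the right side is $(1-\epsilon)|\xi|^{-2}$. On $(-L,0)$ we have $0\leq v\leq e^t$
and $v'=v+e^t/L$, so $v'^2-(1-\epsilon)v^2\leq(\epsilon+3/L)e^{2t}$. Since
$e^{2t}|\xi|^{-2}=\rho^{-2}$, we obtain
\[
H_S\geq\tfrac12\one_{\{|\xi|\geq\rho\}}|\xi|^{-2}-4(\epsilon+3/L)\rho^{-2}
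\]
for all large $\rho$. The number $\epsilon+3/L$ is arbitrarily small.
\end{proof}

\section{Critical Pairs}\label{app:B}

Here $h=-\Delta+V$ acts in $L^2(\R^3)$, with $V$ as in (\ref{hami}). The first lemma is
classical for potentials with pointwise decay. We prove it for the present class.

\begin{lemma}\label{lem:phi}
Let $h\geq0$. If $h$ has no virtual level, then $h\geq c(-\Delta)$. If it has one, then
$h\phi=0$ has a continuous, strictly positive solution $\phi\in H^2_{loc}$ with
$|x|\phi(x)\to1$ as $|x|\to\infty$.
\end{lemma}
\begin{proof}
The inequality $h\geq c(-\Delta)$ excludes a virtual level, by Hardy's inequality. Suppose
that it fails for all $c>0$, and take $f_n$ with $\|\nabla f_n\|=1$ and $(f_n,hf_n)\to0$.
Since $V\in L^{3/2}$, the form $(f,Vf)$ is weakly sequentially continuous on the homogeneous
Sobolev space $\dot H^1\subset L^6$. A weak limit point $\phi$ thus has $(\phi,V\phi)=-1$ and
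$\|\nabla\phi\|\leq1$. So $\phi\neq0$ has zero energy, and $h$ has a virtual level.

Replacing $\phi$ by $|\phi|$, we get a minimizer $\phi\geq0$. It solves $h\phi=0$, so
$\phi=-G*(V\phi)$ with $G=1/(4\pi|x|)$. As $V\phi\in L^{6/5}\cap L^{3/2}$, the
Hardy--Littlewood--Sobolev inequality gives $\phi\in L^r$ for $6\leq r<\infty$. Then
$V\phi\in L^r$ for $6/5\leq r<2$. Hence $\phi$ is bounded and continuous, and
$\phi\in H^2_{loc}$.

Let $Tf=G*(\one_{\{|x|>\ell\}}|V|f)$ and $\tau=\|T1\|_\infty$. By H\"older's inequality,
$\tau\to0$ as $\ell\to\infty$. From
\[
\frac1{|x-x'||x'|}\leq\frac1{|x|}\Bigl(\frac1{|x-x'|}+\frac1{|x'|}\Bigr)
\]
we get $T|x|^{-1}\leq2\tau|x|^{-1}$. Fix $\ell$ with $\tau<1/2$. Iterating
$\phi\leq K|x|^{-1}+T\phi$ gives $\phi\leq K'|x|^{-1}$. For any $\ell$, the function
$-|x|\,G*(\one_{\{|x|\leq\ell\}}V\phi)$ has a limit at infinity and differs from $|x|\phi$ by
at most $2\tau K'$. So $|x|\phi$ has a limit.

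It remains to bound $\phi$ from below. Write $V=V_+-V_-$ with $V_\pm=\max(\pm V,0)$. The
function $\phi$ is the unique solution in $\dot H^1$ of $(-\Delta+V_+)\phi=\sigma$, where
$\sigma=V_-\phi\in L^{6/5}\cap L^2$ is nonnegative and nonzero. The functions
$(-\Delta+V_++k^2)^{-1}\sigma$ are bounded in $\dot H^1$, so they converge weakly to $\phi$
as $k\to0$. By Lemma~\ref{lem:kernel} they dominate $c(-\Delta+k^2)^{-1}\sigma$. Hence
$\phi\geq cG*\sigma\geq c\jp{x}^{-1}$. The limit of $|x|\phi$ is therefore positive, and we
normalize it to $1$.
\end{proof}

We shall use the ground state representation $(f,hf)=\int\phi^2|\nabla(f/\phi)|^2$, valid for
compactly supported $f\in H^1$.

\begin{lemma}\label{lem:model}
(a) Let $h_1,\dots,h_m$, $m\geq0$, have virtual levels and act in the variables
$x_1,\dots,x_m$. Let $y\in\R^n$ with $n\geq3$, and put $z=(x_1,\dots,x_m,y)$. If $f\in H^1$
has compact support in $|z|\geq R$, then, as $R\to\infty$,
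\[
\sum_i(f,h_if)+\|\nabla_yf\|^2\geq\Bigl(\frac{(n+m-2)^2}4-o(1)\Bigr)\|f/|z|\|^2 .
\]
(b) If $h$ has a virtual level and $\gamma>1/2$, then for all $k>0$
\begin{equation}\label{pairres}
\bigl(\sigma,(h+k^2)^{-1}\sigma\bigr)\leq Kk^{-1}\|\jp{x}^\gamma\sigma\|^2 .
\end{equation}
\end{lemma}
\begin{proof}
For a continuous function $w$ on $\R^3$, the vector field $Y_w(x)=x\int_0^1w(tx)t^2dt$
satisfies $\dv Y_w=w$ in the sense of distributions. For smooth $w$ this is a direct
computation, and the general case follows by approximation.

(a) Let $\phi_i$ be the solution for $h_i$ given by Lemma~\ref{lem:phi}. The field
$b_i=\phi_i^{-2}Y_{\phi_i^2}$ is continuous, and $b_i(x)=x+o(|x|)$ because $|x|\phi_i\to1$.
Put $\Phi=\prod\phi_i(x_i)$ and $B=(b_1(x_1),\dots,b_m(x_m),y)$. Then $B=z+o(|z|)$ as
$|z|\to\infty$, and $\dv(\Phi^2B)=(n+m)\Phi^2$. Consequently
\[
\dv\bigl(\Phi^2B|z|^{-2}\bigr)=(n+m-2+o(1))\,\Phi^2|z|^{-2}.
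\]
Multiply by $|g|^2$, where $g=f/\Phi$, and integrate by parts. This gives
\[
(n+m-2-o(1))\|f/|z|\|^2\leq(2+o(1))\,\|f/|z|\|\,\|\Phi\nabla g\| .
\]
By the ground state representation, $\|\Phi\nabla g\|^2$ is the left side of the asserted
inequality.

(b) For $w=\phi^2\jp{x}^{-2\gamma}$ we have $|Y_w|\leq K\jp{x}^{-2}\leq K\phi^2$, since
$2\gamma>1$. The same integration by parts yields
\[
\|\jp{x}^{-\gamma}f\|^2\leq2K\|f\|\,(f,hf)^{1/2}\leq Kk^{-1}\bigl(f,(h+k^2)f\bigr).
\]
This extends to all $f\in H^1$ by density, and (\ref{pairres}) is the dual inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:1}]
Let $S=\{1,2,3\}$ and suppose that $\{1,2\}$ and $\{1,3\}$ are critical. We construct a
function of negative energy. Choose the coordinates $x$ and $z$ to be positive multiples of
$r_2-r_1$ and $r_3-r_1$, scaled so that
\[
H_S=h_1+h_2-2c_0\nabla_x\cdot\nabla_z+V_{23},\qquad c_0>0,
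\]
where $h_1=-\Delta_x+V_{12}$ and $h_2=-\Delta_z+V_{13}$. Let $\phi_1,\phi_2$ be the solutions
from Lemma~\ref{lem:phi}, and put $w=\phi_1^2(x)\phi_2^2(z)$. Take $f=\phi_1(x)\phi_2(z)g$
with real $g\in C_0^\infty(\R^6\setminus\{0\})$. Moving the derivatives from $\phi_1^2$ and
$\phi_2^2$ onto $g^2$, we find
\[
\int\nabla_xf\cdot\nabla_zf
=\int w\Bigl(\nabla_xg\cdot\nabla_zg-\tfrac14\nabla_x\cdot\nabla_z(g^2)\Bigr).
\]
Together with the ground state representation this gives
\begin{equation}\label{efimov}
q_S[f]=\int w\Bigl(|\nabla g|^2+c_0\nabla_xg\cdot\nabla_zg
-c_0\,g\,\nabla_x\cdot\nabla_zg\Bigr)+\int V_{23}\,wg^2 .
\end{equation}

Replace $g$ by $g(\cdot/R)$ and let $R\to\infty$. Since $\phi_i^2\in L^r$ for all $r>3/2$ and
$p<3/2$, Young's inequality shows that $V_{23}w\in L^1(\R^6)$. As $g$ vanishes near the
origin, the last integral in (\ref{efimov}) tends to zero. By dominated convergence the first
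one tends to $Q(g)$, defined as the same integral with $w$ replaced by
$w_\infty=|x|^{-2}|z|^{-2}$. It suffices to find $g$ with $Q(g)<0$.

Let $g_L=\zeta\bigl(L^{-1}\log(|x|^2+|z|^2)\bigr)$, where $\zeta\in C_0^\infty(\R)$ equals $1$
near zero. In $Q(g_L)$ the terms containing $c_0$ are odd in $x$ and integrate to zero. Polar
coordinates in $\R^6$ then give $Q(g_L)=K/L$. Next, the function
$\nabla_x\cdot\nabla_zw_\infty=4\,x\cdot z\,|x|^{-4}|z|^{-4}$ does not vanish identically. So
there is a real $\tilde g\in C_0^\infty(\{x\neq0,\ z\neq0\})$ with
$\int w_\infty\nabla_x\cdot\nabla_z\tilde g=1$. For large $L$ we have $g_L=1$ near the support
of $\tilde g$, and therefore
\[
Q(g_L+t\tilde g)=K/L-c_0t+t^2Q(\tilde g).
\]
This is negative if we first choose $t>0$ small and then $L$ large.
\end{proof}

\end{document}
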